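\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\la{\langle}
\def\ra{\rangle}
\def\sec#1{\bigskip\centerline{\bf #1}\nobreak\bigskip}
\begin{document}

\centerline{\bf Curved poles and quadratic first integrals}
\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} We consider a natural system on a space of constant curvature, of any dimension, which is Liouville integrable by first integrals that are rational in the velocities, of arbitrary degree. We prove that if the potential has a pole of order other than two along a curved, non-isotropic hypersurface, then this hypersurface is a quadric, and the system has a second energy, obtained by central projection on a second quadric. If the quadric is generic, the variables separate in the confocal coordinates. On an arbitrary analytic surface, such a pole forces a quadratic first integral. Finally, we prove that a real polynomial potential on the round two-sphere has a second rational first integral only if it is separable.

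\sec{1. Introduction}

The motion of a particle on a Riemannian manifold under a potential energy $U$ is governed by the Hamiltonian
$$H=H_0+U,\eqno(1.1)$$
where $H_0$ is the kinetic energy. Many of the classical integrable examples have only quadratic first integrals. On a space of constant curvature, Albouy \cite{Alb} explains them by a figure which goes back to Appell \cite{App}: two centered quadrics in a vector space, each carrying a natural system, with a central projection exchanging the two systems. The two energies are two quadratic first integrals, and by Lundmark's theorem \cite{Lun} they generically produce all the others. The two fixed centers problem and the Neumann problem are obtained in this way.

How many of the integrable systems does this figure account for? It does not account for all of them. The Calogero--Moser systems need first integrals of high degree, and the tables of Hietarinta \cite{Hie} contain many planar potentials whose second integral is cubic or quartic. The question is difficult because nothing bounds the degree of the unknown integrals. Direct computation treats one degree at a time (see \cite{Hie}, \cite{NaY}). The theory of Ziglin, Morales and Ramis (\cite{Zig}, \cite{MRS}) treats all degrees at once, but it needs an explicit solution, and the classifications it has produced mostly concern homogeneous potentials (see \cite{MaP}, \cite{Prz}, \cite{Co1}).

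One may notice that in the familiar examples with integrals of high degree, the poles of the potential lie on hyperplanes or are isotropic. We show that there is a theorem behind this observation. {\it If the potential of an integrable system on a space of constant curvature has a curved pole, of order other than two, then the system is one of those given by the two quadrics.} The polar hypersurface itself tells which the second quadric is: it is cut out by the asymptotic cone of that quadric. There is no hypothesis on the dimension, on the degree of the integrals, or on the rest of the potential. For example, let $Q$ be an irreducible real polynomial on $\R^n$, of degree at least three, which changes sign. Then no potential $P/Q$, with $P$ a polynomial not divisible by $Q$, is integrable by rational first integrals.

With two degrees of freedom the curvature need not be constant: a curved pole of order other than two forces a quadratic first integral on any analytic surface. The method also applies to a pole at infinity. It shows that the integrable real polynomial potentials on the two-sphere are the separable ones, such as the axisymmetric potentials and the hierarchy of Wojciechowski \cite{Woj} which begins with Neumann's potential. This is the spherical counterpart of the theorem of Kozlov and Treshchev \cite{KT1} on trigonometric polynomials on a flat torus (see also \cite{Co2}).

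The closest earlier results that we know of concern billiards. At high energy a pole acts as a wall (compare \cite{KT2}). After Bolotin \cite{Bol}, Bialy and Mironov \cite{BiM} and Glutsyuk \cite{Glu} proved that the curved walls of a polynomially integrable billiard on a surface of constant curvature are conics. These results are two-dimensional, and they give no information on a potential away from its pole. For Schr\"odinger operators with inverse square singularities, Chalykh, Feigin and Veselov \cite{CFV} and Taniguchi \cite{Tan} have related commuting operators to hyperplanes and reflections.

What a pole has, and a wall has not, is a complex collision curve with several cycles. The holonomies along these cycles must commute. This principle is a geometric form of the theorem of Morales, Ramis and Sim\'o \cite{MRS}, and its use to determine a potential term by term follows Combot \cite{Co1}. We also use the formal flow of a billiard map near grazing rays, as in Melrose \cite{Mel}, and the characterization of quadrics by a Joachimsthal integral due to Arnold and Tabachnikov \cite{ArT}. The new point is the combination of two limits, one for transversal collisions and one for grazing collisions. Neither requires an explicit solution of the system.

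{\bf Sections 2 and 3} contain the statements and the tools. {\bf Sections 4 and 5} study transversal collisions and produce the quadric. {\bf Section 6} studies grazing collisions and produces the second energy. {\bf Section 7} treats the sphere. {\bf Section 8} discusses the excluded cases. For a double pole we obtain only a partial result.

\sec{2. Screens, poles and leading terms}

We work over $\C$, a real analytic system being replaced by its complexification. Let $V$ be a vector space of dimension $n+1\geq 3$. A {\it space of constant curvature} ${\cal H}\subset V$ is either a quadric $G(q,q)=1$, with the metric induced by a nondegenerate form $G$, or an affine hyperplane avoiding the origin, with a constant nondegenerate metric. Up to a constant factor in the metric, this covers all real signatures. In the language of \cite{Alb}, ${\cal H}$ is a screen. The dual metric is given by a symmetric map $\Gamma:V^*\to V$, which is $G^{-1}$ in the first case and has rank $n$ in the second.

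The projective impulse $q\wedge\dot q$ is constant along a geodesic. So any quadratic form $A$ on $V$ gives a first integral of the free motion,
$$R_A=A(q,q)A(\dot q,\dot q)-A(q,\dot q)^2.\eqno(2.1)$$
The quadrics {\it confocal} to $A(q,q)=0$ are the quadrics $A_\lambda(q,q)=0$, where
$$A_\lambda=A(1+\lambda\Gamma A)^{-1}.\eqno(2.2)$$
This makes sense for small $\lambda$ even if $A$ is degenerate. For a generic $A$, the $n$ roots $u_1,\dots,u_n$ of $A_\lambda(q,q)=0$ are Jacobi's elliptic coordinates on ${\cal H}$.

{\bf 2.1. Definitions.} Consider $(1.1)$ on a complex manifold of dimension $n\geq2$ with a holomorphic nondegenerate metric. Suppose that $U$ is meromorphic, with a pole of order $k\geq1$ along a smooth connected hypersurface $\Sigma$. The pole is {\it curved} if the metric induced on $\Sigma$ is nondegenerate and $\Sigma$ is not totally geodesic. The first condition is automatic for a real hypersurface of a Riemannian manifold.

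The system is {\it integrable} if it has $n$ functionally independent first integrals in involution which are rational in the momenta, with coefficients meromorphic near some point of $\Sigma$. Our arguments are local, and we shrink the domain around a generic point of $\Sigma$ whenever needed.

{\bf 2.2. Theorem.} {\it Consider an integrable system on a space of constant curvature, whose potential has a curved pole of order $k\neq2$ along $\Sigma$. Then $\Sigma$ is contained in a cone $A(q,q)=0$, where $A$ is a quadratic form of rank at least three, and there is a meromorphic function $W(q)$ such that
$$\tfrac12R_A+W$$
is a first integral. If the family $(2.2)$ defines elliptic coordinates, then
$$U=\sum_{i=1}^n{U_i(u_i)\over\prod_{j\neq i}(u_i-u_j)},\eqno(2.3)$$
so that the system is separable and has $n$ independent quadratic first integrals in involution.}

Let $Q$ be the central projection of $q$ on the screen $A(Q,Q)=1$, and change the time so that $Q\wedge Q'=q\wedge\dot q$ (see \cite{Alb}, Section 7). Then $R_A=A(Q',Q')$, and the new first integral is the energy of the projected system. If $A$ is degenerate the screen is a cylinder, and we are in the situation of Theorem 10.8 of \cite{Alb}. In both cases the projection sends $\Sigma$ to infinity.

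{\bf 2.3. Theorem.} {\it Consider an integrable system on an arbitrary surface, whose potential has a curved pole of order $k\neq 2$. Then the system has a quadratic first integral independent of $H$.}

{\bf 2.4. Theorem.} {\it Let $U$ be a real polynomial on the round sphere $S^2\subset\R^3$. If the system has a rational first integral independent of $H$, then it has a quadratic one.}

{\bf 2.5. Corollary.} {\it The same is true of a potential $P/Q$, where $P$ and $Q$ are real polynomials and $Q$ does not vanish on $S^2$, except perhaps when this potential has poles on the complex sphere and all of them are double.}

A function $F$ which is rational in the momenta has a degree, that of its numerator minus that of its denominator, and a homogeneous {\it leading term} $F^\circ$ of this degree. If $F$ is a first integral, $F^\circ$ is a first integral of the free motion. If two functions commute, so do their leading terms. The following is a version of a lemma of Ziglin \cite{Zig}.

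{\bf 2.6. Lemma.} {\it Under the hypotheses of Theorem 2.2 or 2.3, the first integrals $F_1,\dots,F_n$ may be chosen with independent leading terms.}

{\sl Proof.} Give degree one to the momenta and to their differentials. The integer $\delta=\sum\deg F_i-\deg(dF_1\wedge\cdots\wedge dF_n)$ is nonnegative, and it vanishes exactly when the $F_i^\circ$ are independent.

In constant curvature the $F_i^\circ$ are rational functions of $q\wedge\dot q$, by Proposition 2.4 of \cite{Alb}, whose proof holds over $\C$. If they are dependent, they satisfy a weighted homogeneous polynomial relation $\Psi$. Take $\Psi$ of least total degree, and $i$ such that $\partial_i\Psi(F_1^\circ,\dots,F_n^\circ)\neq0$. Replacing $F_i$ by $\Psi(F_1,\dots,F_n)$ lowers $\delta$, so the process ends.

On a surface take $F_1=H$. If $F_2^\circ$ depends on $H_0$, it equals $cH_0^m$, and $m$ is an integer because $H_0$ is not a square. Replacing $F_2$ by $F_2-cH^m$ lowers $\delta$.\qed

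\sec{3. Holonomy near a pole}

Take coordinates $(u,s)$, with $s=(s_1,\dots,s_{n-1})$, such that $\Sigma$ is $u=0$ and $du$ is orthogonal to the $ds_i$. Then
$$H={p_u^2\over2\mu(u,s)}+T(u,s,p_s)+U,$$
and on the level $H=h$ we have
$$p_u^2=\Pi(u),\qquad\hbox{where}\qquad \Pi(u)=2\mu(h-T-U).\eqno(3.1)$$
We regard $\Pi(u)$ as a function on $T^*\Sigma$ depending on the parameters $u$ and $h$. With $u$ as the independent variable, the trajectories are the solutions of the {\it reduced system} on $T^*\Sigma$, with Hamiltonian $-\sqrt{\Pi(u)}$. First integrals in involution remain in involution on $T^*\Sigma$ when $u$ and $h$ are fixed.

{\bf 3.1. Scalings.} The following situation will occur three times. We introduce a small parameter $\sigma$, put $u=\sigma^2r$, and write $p_s$ and $h$ as negative powers of $\sigma$ times new variables $\eta$ and $\tilde h$. We choose coordinates $\xi$ on $T^*\Sigma$, such that $(s,\eta)$ is holomorphic in $(\xi,\tilde h,\sigma)$, and we obtain two properties.

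(i) Up to a power of $\sigma$, $\Pi$ equals $v^2+O(\sigma)$, where $v^2$ is a Laurent polynomial in $r$, with coefficients depending on $(\xi,\tilde h)$. For generic coefficients its zeros in $\C^*$ are simple.

(ii) The reduced system is $d\xi/dr=\{\xi,K(r)\}$, where $K(r)$ is $-\sqrt\Pi$ times a power of $\sigma$, and the vector field $\{\cdot,K(r)\}$ is holomorphic and $O(\sigma)$ where $rv\neq0$.

The {\it collision curve} ${\cal C}$ is the curve of the pairs $(r,v)$, with $rv\neq0$. We put $dt=dr/v$. Integrating the reduced system along a loop $\gamma$ of ${\cal C}$ gives a holonomy $g_\gamma$, holomorphic in $(\xi,\tilde h,\sigma)$ and equal to the identity for $\sigma=0$. It preserves each first integral, restricted to the section $r=r_0$ through the base point of $\gamma$. We take $r_0$ generic.

{\bf 3.2. Lemma.} {\it Suppose that the system is integrable. Below, ``lowest term'' refers to the powers of $\sigma$.

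{\rm(a)} Let $\Phi$ be the lowest term of a first integral on the section, and $Y(r)$ the lowest term of $\{\cdot,K(r)\}$. Then the vector field $\oint_\gamma Y(r)\,dr$ annihilates $\Phi$.

{\rm(b)} If the lowest term of $\{\Pi(\sigma^2r),\Pi(\sigma^2r')\}$ is $L(r')-L(r)$, then the classes of $dt$ and $L\,dt$ in $H^1({\cal C},\C)$ are linearly dependent.}

{\sl Proof.} Consider the field of formal Laurent series in $\sigma$ with coefficients meromorphic in $(\xi,\tilde h)$. The restrictions of $F_1,\dots,F_n$ to the section belong to it. They are in involution. They are independent as functions of $(\xi,\tilde h)$, since the section is transversal to the flow. So their differentials in $\xi$ span a space of dimension $n-1$, which is Lagrangian. Consequently, two elements of the field which commute with all the $F_i$ commute with each other.

As $g_\gamma$ is the identity modulo $\sigma$, it has a formal logarithm. This is a derivation, which annihilates whatever $g_\gamma$ preserves. By the Magnus formula \cite{Mag} it is the Hamiltonian field of
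$$f_\gamma=\oint_\gamma K(r)\,dr+\cdots,$$
where the dots stand for iterated integrals of iterated brackets of the $K(r)$. The series converges formally, since by (ii) a bracket with $K(r)$ raises the order in $\sigma$. Thus $\{F,f_\gamma\}=0$ for each first integral $F$, and the lowest term of this identity is (a).

It follows that $\{f_\gamma,f_{\gamma'}\}=0$ for any two loops with the same base point. The expansion of this bracket begins with $\oint_\gamma\oint_{\gamma'}\{K(r),K(r')\}\,dr\,dr'$. By the Jacobi identity, all the other terms are obtained from some $\{K(r),K(r')\}$ by at least one more bracket with $K$, so they are of higher order. Since $\{\sqrt\Pi,\sqrt{\Pi'}\}=\{\Pi,\Pi'\}/(4\sqrt\Pi\sqrt{\Pi'})$, the lowest term gives
$$\oint_\gamma dt\oint_{\gamma'}L\,dt-\oint_{\gamma'}dt\oint_\gamma L\,dt=0.$$
This is (b).\qed

The three collision curves that we need are those of the next lemma. All the coefficients $c_i$ are nonzero, and $v^2$ has simple zeros.

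{\bf 3.3. Lemma.} {\it {\rm(a)} If $v^2=c_0+c_{-k}r^{-k}$ and $k\neq2$, then $dt$ is not exact.

{\rm(b)} Let $v^2=c_1r+c_0+c_{-k}r^{-k}$, with $k\neq2$. Let $j\geq-k$, $j\neq0$. For generic $c_0$, the classes of $dt$ and $r^jdt$ are independent.

{\rm(c)} Let $v^2=c_0+c_{-2}r^{-2}+c_{-k-2}r^{-k-2}$. If $-k-2<j<0$, the classes of $dt$ and $r^jdt$ are independent. If $k\neq4$, so are those of $dt$ and $(r^2+\lambda r^{2-k})dt$, for any $\lambda$.}

{\sl Proof.} Let $L\neq0$ be a Laurent polynomial such that $L\,dt$ is exact. A primitive is an algebraic function, regular where $r\neq0,\infty$, and we may take it odd in $v$. So it is $v$ times a Laurent polynomial. For $v^2=\sum c_ir^i$ we have
$$d(r^mv)=L_m\,dt,\qquad L_m=\sum_i\Bigl(m+{i\over2}\Bigr)c_i\,r^{m+i-1}.$$
Thus $L$ is a linear combination of the $L_m$. Call $m_0\leq m_1$ the extreme indices which occur. We compare the highest and the lowest terms.

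(a) If $L=1$, the highest term gives $m_1=1$. The term $(m_0-k/2)c_{-k}r^{m_0-k-1}$ has negative degree, so $m_0=k/2$. As $m_0$ is an integer and $m_0\leq1$, we get $k=2$.

(b) Suppose first that $j<0$ and that $L$ is a combination of $1$ and $r^j$. Since $L_m$ has degree $m$, we have $m_0\leq m_1\leq0$. Then $L$ has a nonzero term of degree $m_0-k-1<j$, a contradiction.

Suppose now that $j>0$. Independence means that some determinant of periods does not vanish. Such a determinant is analytic in the coefficients, and up to rescaling the curve depends only on $c_0^{k+1}/(c_1^kc_{-k})$. So one curve with independent classes is enough. Take $v^2=1-\epsilon r-r^{-k}$, with $\epsilon>0$ small. By (a) there is a fixed loop on which $\oint dt$ has a nonzero limit as $\epsilon\to0$. On this loop the ratio $\oint r^jdt/\oint dt$ remains bounded. Consider next the cycle around the two positive zeros $r_-\sim1$ and $r_+\sim1/\epsilon$. On $[r_-,r_+]$ the function $v^2$ is concave, and its maximum is less than $1$ and tends to $1$. Hence
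$$\int_{r_-}^{r_+}{dr\over v}\leq{2(r_+-r_-)\over\max v}=O(\epsilon^{-1}),\qquad\int_{r_-}^{r_+}{r^jdr\over v}\geq\int_{r_-}^{r_+}r^jdr\sim{\epsilon^{-j-1}\over j+1}.$$
On this cycle the ratio tends to infinity. The two ratios differ, so the classes are independent.

(c) Here
$$L_m=mc_0r^{m-1}+(m-1)c_{-2}r^{m-3}+(m-1-k/2)c_{-k-2}r^{m-k-3}.$$
If $L$ is a combination of $1$ and $r^j$, then $m_0\leq m_1\leq1$, and $L$ has a nonzero term of degree $m_0-k-3<j$, a contradiction. In particular $dt$ is not exact. If $L=r^2+\lambda r^{2-k}+c$, then $m_1=3$. The degree $m_0-k-3$ is at most $-k$, so the corresponding coefficient must vanish. Thus $m_0=1+k/2\leq3$, and $k$ is $2$ or $4$. If $k=2$, $L$ is a combination of $L_3$ and $L_2$, and nothing cancels the term in $r^{-2}$ of $L_3$.\qed

\sec{4. Transversal collisions}

In this section the metric is arbitrary. We use geodesic normal coordinates $(\rho,s)$ along $\Sigma$, so that
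$$H=\tfrac12p_\rho^2+T(\rho,s,p_s)+U,\qquad U=b(s)\rho^{-k}+\cdots,\qquad b\neq0.$$
We put $T_0=T(0,s,p_s)$. Along a geodesic, $\ddot\rho=-\partial_\rho T$. The restriction $\kappa(s,p_s)$ of this quantity to $\rho=0$ is the second fundamental form of $\Sigma$.

A covector based on $\Sigma$ has coordinates $(s,p_s,p_\rho)$. Where $p_\rho\neq0$ we may also use $(s,p_s,h)$, with $h=T_0+p_\rho^2/2$. For $k\neq2$ we choose a branch of $b^{1/(k-2)}$ and put
$$J=b^{2/(k-2)}p_\rho^2.\eqno(4.1)$$

{\bf 4.1. Lemma.} {\it Suppose that the system is integrable, and let $F\neq0$ be a first integral, rational in the momenta. Then $F^\circ$ has a well-defined nonzero restriction $\varphi$ to the covectors based on $\Sigma$, and $\varphi$ is even in $p_\rho$. If $k\neq2$, then $\{\varphi,J\}=0$ on $T^*\Sigma$ for each fixed $h$.}

{\sl Proof.} For $\alpha\geq k$, give weight $1$ to $\rho$, weight $-\alpha/2$ to the momenta and weight $0$ to $s$. Write $F$ as a quotient of two polynomials in the momenta with holomorphic coefficients, and let $F_\alpha$ be the quotient of their parts of lowest weight. The part of the Poisson bracket in $(\rho,p_\rho)$ has lower weight than the part in $(s,p_s)$. So $F_\alpha$ and $H_\alpha$ commute for the bracket in $(\rho,p_\rho)$ alone.

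For $\alpha>k$ we have $H_\alpha=p_\rho^2/2+T_0$. So $F_\alpha$ does not depend on $\rho$, and is therefore homogeneous in the momenta. For $\alpha'$ close to $\alpha$, $F_{\alpha'}$ is the lowest part of $F_\alpha$ for the weights $\alpha'$. Thus $F_\alpha$ is locally constant, hence constant, on $\alpha>k$. For large $\alpha$ it is the lowest term in $\rho$ of $F^\circ$. So $\varphi$ exists and equals $F_\alpha$.

For $\alpha=k$ we have $H_k=E+T_0$, with $E=p_\rho^2/2+b\rho^{-k}$. The generic level curve of $E$ in the $(\rho,p_\rho)$ plane is irreducible, so $F_k=\Phi(s,p_s,E)$, with $\Phi$ homogeneous and rational in $(p_s,E)$. Taking the lowest part for $\alpha$ slightly larger than $k$ gives
$$\varphi=\Phi(s,p_s,p_\rho^2/2),$$
which is even in $p_\rho$.

Now put $\rho=\sigma^2r$, $p_s=\sigma^{-k}\eta$, $h=\sigma^{-2k}\tilde h$ and $\xi=(s,\eta)$. This is a scaling in the sense of 3.1, with
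$$v^2=2(E-br^{-k}),\qquad E=\tilde h-T_0(s,\eta),\qquad K=-\sigma^2\bigl(v+O(\sigma)\bigr)$$
for the canonical bracket in $(s,\eta)$. The lowest term of $F$ on the section is $\Phi(s,\eta,E)$. By Lemma 3.2(a) it commutes with $\oint_\gamma v\,dr$. Rescaling $r$ shows that
$$\oint_\gamma v\,dr=c_\gamma E^{1/2-1/k}b^{1/k},$$
with $c_\gamma$ constant. The derivative of the left-hand side in $E$ is $\oint_\gamma dt$. If $k\neq2$, Lemma 3.3(a) gives a loop with $c_\gamma\neq0$. The right-hand side is then a nonzero multiple of $J^{(k-2)/2k}$.\qed

{\bf 4.2. The billiard map.} Suppose that the pole is curved. Consider the covectors based on $\Sigma$ with $p_\rho$ small and $(s,p_s)$ close to a point where $\kappa\neq0$. The corresponding geodesic meets $\Sigma$ again after a time $\tau=-2p_\rho/\kappa+O(p_\rho^2)$. The billiard map $B$ follows the geodesic to this second point and then changes the sign of $p_\rho$. It is holomorphic, and
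$$s\circ B=s+O(p_\rho),\qquad p_s\circ B=p_s+O(p_\rho),\qquad p_\rho\circ B=p_\rho+O(p_\rho^2).\eqno(4.2)$$
Each $\varphi$ of Lemma 4.1 is preserved by $B$, because $F^\circ$ is constant on geodesics and $\varphi$ is even in $p_\rho$.

{\bf 4.3. Proposition.} {\it Under the hypotheses of Theorem 2.2 or 2.3, $J\circ B=J$.}

{\sl Proof.} Choose the $F_i$ as in Lemma 2.6. The covectors based on $\Sigma$ form a section of the geodesic flow where $p_\rho\neq0$. So the functions $\varphi_1,\dots,\varphi_n$ are independent, and they are in involution for each fixed $h$. For generic $h$ their differentials on $T^*\Sigma$ therefore span a Lagrangian space, of dimension $n-1$. By Lemma 4.1 this space contains the differential of $J$. The full differentials $d\varphi_i$ span a space of dimension $n$, which must then contain $dh$. Hence $dJ$ is a linear combination of the $d\varphi_i$, with meromorphic coefficients.

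Consider the field of formal Laurent series in $p_\rho$ with coefficients meromorphic in $(s,p_s)$. By $(4.2)$ the operator $B^*-1$ raises the order in $p_\rho$. So $Z=\log B^*$ is well defined, and it is a formal vector field. It annihilates the $\varphi_i$, hence also $J$. Then $B^*J=e^ZJ=J$.\qed

\sec{5. The polar hypersurface is a quadric}

The function $J$ has the form of Joachimsthal's integral of the billiard in an ellipsoid. The next argument is essentially that of \cite{ArT}, written with the projective impulse.

{\bf 5.1. Proposition.} {\it Under the hypotheses of Theorem 2.2, there is a quadratic form $A$ of rank at least three such that, for $q\in\Sigma$, we have $A(q,q)=0$ and $\Gamma(Aq,Aq)\neq0$.}

{\sl Proof.} For $q\in\Sigma$, let $N(q)\in V^*$ be the linear form which vanishes on $q$ and equals $b^{1/(k-2)}d\rho$ on $T_q{\cal H}$. Then $J=\la N(q),\dot q\ra^2$. Let a short chord leave $q\in\Sigma$ with velocity $\dot q$ and reach $q'\in\Sigma$ with velocity $\dot q'$. By Proposition 4.3, and by $(4.2)$ for the sign,
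$$\la N(q),\dot q\ra=-\la N(q'),\dot q'\ra.$$
Write $q'=\alpha q+\beta\dot q$ and $q=\alpha'q'+\beta'\dot q'$. Since $q\wedge\dot q=q'\wedge\dot q'$, we have $\beta'=-\beta$. Hence
$$\la N(q),q'\ra=\la N(q'),q\ra.\eqno(5.1)$$
The pairs $(q,q')$ so obtained fill an open subset of $\Sigma\times\Sigma$, so $(5.1)$ holds for all pairs.

As $\Sigma$ is not totally geodesic, it contains a basis of $V$. Let $q'$ run through this basis. Then $(5.1)$ shows that $N$ is the restriction to $\Sigma$ of a linear map $A:V\to V^*$, and that $A$ is symmetric. On $\Sigma$ we have $A(q,q)=\la N(q),q\ra=0$ and $\Gamma(Aq,Aq)=b^{2/(k-2)}\neq0$. A quadric cone of rank one or two is made of hyperplanes, so the rank of $A$ is at least three.\qed

On an arbitrary surface we cannot speak of quadrics, but we still obtain the coordinates that we need (compare \cite{GIT}).

{\bf 5.2. Proposition.} {\it Under the hypotheses of Theorem 2.3, there are coordinates $(u,s)$ in which $\Sigma$ is $u=0$ and}
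$$H_0={p_u^2+p_s^2\over2\bigl(\alpha(u)+\beta(s)\bigr)}.\eqno(5.2)$$

{\sl Proof.} Fix $q_0\in\Sigma$ where the geodesic curvature is not zero. Along a geodesic starting at $q_0$, the function $\rho$ has a simple zero at the initial time, except for the tangent direction, where the zero is double. The set of complex directions is compact. So, for $q$ close to $q_0$, any geodesic through $q$ meets $\Sigma$ near $q_0$. We follow one intersection point, or two if the direction is close to the tangent. In the latter case $J$ has the same value at both points, by Proposition 4.3.

Call $R(q,p)$ this value of $J$. By the Weierstrass preparation theorem, $R$ is holomorphic for $p\neq0$. It is homogeneous of degree two in $p$, so by Hartogs' theorem it is a quadratic form in $p$. By construction it is a first integral of the free motion, equal to $J$ on $\Sigma$. There it has two distinct eigenvalues, and $d\rho$ is an eigenvector. A quadratic first integral with distinct eigenvalues gives coordinates of the form $(5.2)$, whose differentials are its eigenvectors (see \cite{Dar}). So $\Sigma$ is a coordinate line.\qed

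\sec{6. Grazing collisions and the second energy}

So far we have used only the most singular coefficient of $U$. All the others will be controlled by the trajectories which are nearly tangent to $\Sigma$.

In coordinates $(u,s)$ as in Section 3, we split $(3.1)$ as
$$\Pi(u)=\Pi_0(u)-\tilde U(u),\qquad\Pi_0(u)=2\mu h-\la p_s,S(u)p_s\ra,\qquad\tilde U=2\mu U.$$
Here $S(u):T^*\Sigma\to T\Sigma$ is symmetric, and $S_0=S(0)$ is invertible. We say that the coordinate $u$ is {\it separating} if, for all $u$, $u'$ and $h$,
$$\{\Pi_0(u),\Pi_0(u')\}=0,\qquad S(u)S_0^{-1}S(u')=S(u')S_0^{-1}S(u).\eqno(6.1)$$
This is a property of the metric alone. It clearly holds for $(5.2)$.

{\bf 6.1. Lemma.} {\it Let $A$ be as in Proposition 5.1. Let $u(q)$ be the small root of $A_u(q,q)=0$, and let the $s_i$ be constant on the gradient lines of $u$. Then $u$ is separating, and $p_u=A(q,\dot q)/2$ on $\Sigma$.}

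{\sl Proof.} By $(2.2)$, the derivative of $A_\lambda(q,q)$ at $\lambda=0$ is $-\Gamma(Aq,Aq)\neq0$. So $u$ is well defined, and on $\Sigma$ we have $du=2Aq/\Gamma(Aq,Aq)$. This gives $\mu=\Gamma(Aq,Aq)/4$ and $p_u=\mu\dot u=A(q,\dot q)/2$.

Suppose first that $A$ is generic. We may take $u=u_1$ and $s=(u_2,\dots,u_n)$. By Jacobi's formula \cite{Jac} there is a polynomial $f$ such that
$$H_0=\sum_{i=1}^n{f(u_i)p_i^2\over\prod_{j\neq i}(u_i-u_j)}.$$
Let $\Delta(u)=\prod_{j\geq2}(u-u_j)$, and let $\ell_2,\dots,\ell_n$ be the Lagrange interpolation polynomials for the nodes $u_2,\dots,u_n$. Then
$$f(u)\Pi_0(u)=h\Delta(u)+\sum_{i\geq2}f(u_i)p_i^2\,\ell_i(u).\eqno(6.2)$$
This is the polynomial in $u$ of degree $n-1$, with leading coefficient $h$, which takes the value $f(u_i)p_i^2$ at $u_i$. These are separated relations, so its coefficients are in involution by St\"ackel's theorem. Moreover all the $S(u)$ are diagonal. So $(6.1)$ holds.

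For an arbitrary $A$, perform the construction of the lemma for all the forms close to $A$. The coordinates depend holomorphically on the form, so $(6.1)$ follows by continuity.\qed

{\bf 6.2. Proposition.} {\it Consider an integrable system whose potential has a curved pole of order $k\neq2$ along $u=0$, where $u$ is a separating coordinate. Write $\tilde U=\sum_{j\geq-k}w_j(s)u^j$. Then
$$d_s\tilde U(u)=S_0^{-1}S(u)\,dw_0,\eqno(6.3)$$
and the following function is a first integral:}
$$I=2\mu(0,s)\bigl(H-T(0,s,p_s)\bigr)-w_0(s).\eqno(6.4)$$

{\sl Proof.} Let $\theta(u)=d_s\tilde U(u)-S_0^{-1}S(u)dw_0$. This is a Laurent series in $u$ whose coefficients are 1-forms on $\Sigma$, and it has no term in $u^0$. By $(6.1)$, up to the sign convention for the bracket,
$$\{\Pi(u),\Pi(u')\}=2\la p_s,\,S(u)\theta(u')-S(u')\theta(u)\ra.\eqno(6.5)$$
Suppose that $\theta\neq0$, and let $\theta_ju^j$ be its first term. Then $j\geq-k$ and $j\neq0$. The homogeneous part of lowest degree in $(u,u')$ of $(6.5)$ is
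$$2\la p_s,S_0\theta_j\ra(u'^j-u^j).\eqno(6.6)$$

Put $u=\sigma^2r$, $p_s=\sigma^{-k-1}\eta$ and $h=\sigma^{-2k-2}\tilde h$. Write $P_0+P_1u+\cdots$ for $\Pi_0(u)$ evaluated at $(s,\eta,\tilde h)$, with $\tilde h\neq0$. The hypersurface $P_0=0$ of $T^*\Sigma$ is smooth, and consists of the covectors of energy $\tilde h$ tangent to $\Sigma$. On it $P_1=-2\mu\,\partial_uT$ is a nonzero multiple of the second fundamental form. We work near a point of this hypersurface where $P_1\neq0$ and $w_{-k}\neq0$.

Complete $P_0$ to a system of coordinates $(P_0,y)$ on $T^*\Sigma$, and take
$$\xi=(x,y),\qquad x=P_0/\sigma^2.$$
Then $\Pi=\sigma^{-2k}(v^2+O(\sigma^2))$, with
$$v^2=P_1r+x-w_{-k}r^{-k},$$
where $P_1$ and $w_{-k}$ are taken at $P_0=0$. For the canonical bracket in $(s,\eta)$, the reduced Hamiltonian is
$$K=-\sigma^{k+3}\sqrt\Pi=-\sigma^3\bigl(v+O(\sigma^2)\bigr).$$
The brackets of the coordinates $\xi$ are holomorphic after multiplication by $\sigma^2$. So $\{\cdot,K\}=O(\sigma)$, and we have a scaling in the sense of 3.1.

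The linear form $\la\eta,S_0\theta_j\ra$ cannot vanish on an open subset of $P_0=0$, since the fibers of this hypersurface are nondegenerate affine quadrics centered at the origin. As $(6.5)$ is homogeneous in $p_s$ and does not contain $h$, its lowest term in $\sigma$ comes from $(6.6)$, and is a nonzero multiple of $r'^j-r^j$. By Lemma 3.2(b), the classes of $dt$ and $r^jdt$ are dependent. But $x$ is arbitrary, and this contradicts Lemma 3.3(b). Hence $\theta=0$, which is $(6.3)$.

On the level $H=h$ the function $I$ equals $\Pi_0(0)-w_0$, which does not depend on $u$. Its bracket with $\Pi(u)$ is $2\la p_s,S_0\theta(u)\ra=0$. So it is constant along the solutions of the reduced system.\qed

{\bf 6.3. End of the proofs of Theorems 2.2 and 2.3.} Proposition 6.2 applies, by Proposition 5.1 and Lemma 6.1 in the first case and by Proposition 5.2 in the second. The first integral $I$ is quadratic, and its leading term equals $p_u^2$ on $\Sigma$. This term is not a multiple of $H_0$, so $I$ is independent of $H$. This proves Theorem 2.3.

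In constant curvature, $p_u^2=A(q,\dot q)^2/4=-R_A/4$ on $\Sigma$. Two first integrals of the free motion which agree on $\Sigma$ are equal. So $-2I$ has the form $R_A/2+W$.

Suppose finally that $(2.2)$ defines elliptic coordinates. Then $f(u)\tilde U=\Delta(u)U$. By $(6.2)$ and $(6.3)$, for $j\geq2$, the derivative $\partial(\Delta U)/\partial u_j$ is $\ell_j(u)$ times a function of $s$. Integrating in $s$, we get $\Delta U=U_1(u)+Y(u,s)$, where $Y$ is a polynomial in $u$ of degree at most $n-2$. As $\ell_j(u_i)=0$ for $j\neq i$, the value $Y(u_i,s)$ depends only on $u_i$. Call it $-U_i(u_i)$. Lagrange's interpolation formula for $Y$ then gives $(2.3)$.\qed

\sec{7. Polynomial potentials on the sphere}

A polynomial has its pole on the conic at infinity of the complex sphere. The metric also has a pole there, so Theorem 2.2 does not apply. But Section 3 does.

We parametrize $q_1^2+q_2^2+q_3^2=1$ by
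$$q_1+iq_2={1\over y},\qquad q_1-iq_2={x^2+y^2\over y},\qquad q_3={ix\over y}.$$
The metric is $-(dx^2+dy^2)/y^2$, and the conic at infinity is $y=0$. A polynomial whose degree on the sphere is $k\geq1$ takes the form
$$U=b(x)y^{-k}+b_1(x)y^{1-k}+b_2(x)y^{2-k}+\cdots,$$
with polynomial coefficients. After a rotation, $b$ has degree $2k$.

Near a point where $b\neq0$, take a solution $\psi$ of $\psi'^k=b(\psi)$. Define coordinates $(\rho,s)$ by $x\pm iy=\psi(s\pm i\rho)$. The metric becomes $-a(d\rho^2+ds^2)$, and
$$a=\rho^{-2}+a_0(s)+a_2(s)\rho^2+\cdots,\qquad aU=\rho^{-k-2}+\sum_{j>-k-2}w_j(s)\rho^j,$$
where $a$ is even in $\rho$ and $a_0=(\psi''/\psi')^2-\frac23\psi'''/\psi'$. The curvature equation is $(\partial_\rho^2+\partial_s^2)\log a=2a$. For $m\geq2$ it expresses $((m+1)(m+2)-2)a_m$ in terms of the preceding coefficients. So $a_0$ determines $a$, and in particular
$$10a_2=6a_0^2-a_0''.\eqno(7.1)$$

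{\bf 7.1. Lemma.} {\it Let $U$ be a complex polynomial with a rational first integral independent of $H$. Then $w_j$ is constant for $j<\min(0,2-k)$. If $k\neq4$, $a_2$ is constant. If $a_m$ is constant for all $m\geq2$, then $w_j$ is constant for all $j<0$.}

{\sl Proof.} Here $\Pi(\rho)=2aU-2ha-p_s^2$, so that, up to sign,
$$\{\Pi(\rho),\Pi(\rho')\}=2p_s\bigl(\partial_s\Pi(\rho')-\partial_s\Pi(\rho)\bigr).$$
Put $\rho=\sigma^2r$, $p_s=\sigma^{-k-2}\eta$, $h=\sigma^{-2k}\tilde h$ and $\xi=(s,\eta)$. This is a scaling in the sense of 3.1, with
$$v^2=-\eta^2-2\tilde hr^{-2}+2r^{-k-2},\qquad K=-\sigma^2\bigl(v+O(\sigma)\bigr).$$
The coefficient of $\sigma^{2j}$ in $\partial_s\Pi/2$ is
$$L=w_j'r^j-\tilde ha_{j+k}'r^{j+k}.$$
Terms independent of $r$, such as those containing $a_0'$ and $w_0'$, disappear from the bracket. Take the least $j$ for which $L$ depends on $r$. By Lemma 3.2(b), the classes of $dt$ and $L\,dt$ are dependent. By Lemma 3.3(c), it cannot happen that $j<0$ and that $L$ is $w_j'r^j$ plus a constant. This gives the first and the third assertions. It also shows that if $a_2'\neq0$, then the least $j$ is $2-k$. By Lemma 3.3(c) again, $k=4$.\qed

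{\bf 7.2. Lemma.} {\it If moreover $U$ is real, then $a_2$ is constant also when $k=4$.}

{\sl Proof.} We have $x=\psi-\rho^2\psi''/2+\cdots$ and $y=\rho\psi'-\rho^3\psi'''/6+\cdots$. Using $b=\psi'^4$ and $b'=4\psi'^2\psi''$, where $b$, $b'$ and $b_2$ are evaluated at $\psi$, we find
$$w_{-4}=a_0+{2\psi'''\over3\psi'}-{b'\psi''\over2b}+{b_2\over\psi'^2}={16bb_2-b'^2\over16\psi'^6}.$$
By Lemma 7.1 this is constant. So the polynomial $(16bb_2-b'^2)^2$ is a constant multiple of $b^3$, and $b$ has no simple zero.

Complex conjugation acts on the conic at infinity without a fixed point, and preserves the multiplicities of the eight zeros of $b$. These multiplicities are therefore $(2,2,2,2)$ or $(4,4)$. So $b=c^2$, with $c$ of degree four, and we may suppose that $\psi'^2=c(\psi)$. Now $c$ is the leading coefficient of a complex quadratic potential. This potential defines the same function $a$, and it has Neumann's first integral. Lemma 7.1, applied to it with $k=2$, shows that $a_2$ is constant.\qed

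{\sl Proof of Theorem 2.4.} We may suppose that $U$ is not constant. By the two lemmas $a_2$ is constant. By $(7.1)$, there are constants $g_2=20a_2$ and $g_3$ such that
$$a_0''=6a_0^2-g_2/2,\qquad a_0'^2=4a_0^3-g_2a_0-g_3.$$
Let $\wp$ be the Weierstrass function with these invariants, possibly degenerate. It satisfies the same two equations. A direct substitution then shows that $a_0(s)-\wp(i\rho)$ satisfies the curvature equation. Since $a_0$ determines $a$,
$$a=\alpha(\rho)+a_0(s),\qquad\alpha(\rho)=-\wp(i\rho).$$
By the last assertion of Lemma 7.1, $\partial_\rho\partial_s(aU)$ is holomorphic at $\rho=0$.

The function $R=(\alpha p_s^2-a_0p_\rho^2)/a$ is a first integral of the free motion. So it is a quadratic form in $q\wedge\dot q$ (see \cite{Alb}, Sections 2 and 5), and it is not a multiple of $H_0$. It is the leading term of a quadratic first integral of our system exactly when the 1-form
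$$\omega=\alpha\,\partial_sU\,ds-a_0\,\partial_\rho U\,d\rho$$
is exact. Up to sign, $\omega$ is $R$, viewed as an endomorphism, applied to $dU$. So $\omega$ is a polynomial 1-form on the complex sphere, and the quotient of $d\omega$ by the area form is a polynomial function. Up to a constant factor this quotient is
$$a^{-1}\partial_\rho\partial_s(aU)=O(\rho^2).$$
A nonzero polynomial function cannot tend to zero along an open piece of the conic at infinity. So $d\omega=0$. The sphere is simply connected, so $\omega$ is exact, and we have a quadratic first integral. Its real part or its imaginary part is independent of $H$.\qed

{\sl Proof of Corollary 2.5.} A rational function without a polar curve on the complex sphere is a polynomial, and Theorem 2.4 applies. Otherwise take a polar curve of order $k\neq2$. It has no real point. Every complex great circle has a real point, and so does every isotropic curve, these curves being the rectilinear generators of the sphere. So the pole is curved, and Theorem 2.2 applies. The 1-form obtained by applying $R_A$ to $dU$ is rational and locally closed. It is thus closed, and therefore exact on the real sphere, where it is smooth. We conclude as above.\qed

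\sec{8. The excluded cases}

{\bf 8.1. Flat poles.} The curvature of $\Sigma$ is a necessary hypothesis in Theorems 2.2 and 2.3. The planar potential $U=\frac{16}3x^3+xy^2+\nu y^{-6}$, which appears in \cite{Hie}, has a pole of order six along a line. It is not separable, but it has the quartic first integral
$$(p_y^2+2\nu y^{-6})^2+4xy^2p_y^2-\tfrac43y^3p_xp_y-\tfrac43x^2y^4-\tfrac29y^6+8\nu xy^{-4}.$$

{\bf 8.2. Double poles.} For $k=2$ both steps of the proof fail. The form $dt$ is exact on the curve of Lemma 3.3(a), and $r\,dt$ is cohomologous to a multiple of $dt$ on the curve of Lemma 3.3(b). We do not know whether Theorem 2.2 remains true. The invariance of the $\varphi_i$ under the billiard map does remain true, and in dimension two it leads to the problem solved in \cite{BiM} and \cite{Glu}. In higher dimension it gives the first half of Theorem 2.2 under the following hypotheses.

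{\bf 8.3. Proposition.} {\it Consider a system on a space of constant curvature, integrable by first integrals polynomial in the momenta. Suppose that the potential has a curved pole, of any order, along an algebraic hypersurface $\Sigma$ whose second fundamental form has rank at least two. Then $\Sigma$ is contained in a quadric cone.}

{\sl Proof.} The proof of Lemma 2.6 keeps the $F_i$ polynomial in the momenta. Let $X$ be the geodesic vector field of $\Sigma$. Along a short chord,
$$\rho(t)=p_\rho t+\tfrac12\kappa t^2+\tfrac16\bigl(X\kappa+O(p_\rho)\bigr)t^3+\cdots.$$
So $B$ moves $(s,p_s)$ by $\tau X+O(\tau^2)$, and
$$p_\rho\circ B=p_\rho\Bigl(1+{\tau\,X\kappa\over3\kappa}+O(\tau^2)\Bigr).\eqno(8.1)$$

Write $\varphi_i=\Phi_i(s,p_s,h-T_0)$, as in Lemma 4.1. The invariance under $B$ shows that $X$ annihilates the functions $\Phi_i(s,p_s,0)$. The involution of the $\varphi_i$ at fixed $h$ then implies the involution of these $n$ functions on $T^*\Sigma$, which has dimension $2n-2$. So they are dependent. They are algebraic, so they satisfy a polynomial relation $\Psi$. As the $\varphi_i$ are independent and even in $p_\rho$,
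$$\Psi(\varphi_1,\dots,\varphi_n)=p_\rho^{2m}\chi(s,p_s)+O(p_\rho^{2m+2}),$$
where $m\geq1$ and $\chi\neq0$ is a polynomial in $p_s$. This function is preserved by $B$. By $(8.1)$, this means at first order in $\tau$ that $X(\chi^3\kappa^{2m})=0$.

The flow of $X$ preserves each component of the zero set of a holomorphic first integral, so it preserves $\kappa=0$. A geodesic of $\Sigma$ along which $\kappa=0$ is a geodesic of ${\cal H}$. Thus $\Sigma$ contains all its asymptotic tangent lines. Consider the image of $\Sigma$ in the projective space of $V$, and cut it by a generic three-dimensional subspace. As $\kappa$ has rank at least two, we get a non-planar surface with two distinct lines through its general point. Such a surface is a quadric. By Bertini's theorem the image of $\Sigma$ has degree two.\qed

\begin{thebibliography}{99}

\bibitem{Alb} A. Albouy, Projective dynamics and first integrals, Regul. Chaotic Dyn. 20 (2015), 247--276; arXiv:math-ph/0612031.

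\bibitem{App} P. Appell, De l'homographie en m\'ecanique, Amer. J. Math. 12 (1890), 103--114.

\bibitem{ArT} M. Arnold, S. Tabachnikov, Remarks on Joachimsthal integral and Poritsky property, Arnold Math. J. 7 (2021), 483--491.

\bibitem{BiM} M. Bialy, A. E. Mironov, Angular billiard and algebraic Birkhoff conjecture, Adv. Math. 313 (2017), 102--126.

\bibitem{Bol} S. V. Bolotin, Integrable billiards on surfaces of constant curvature, Math. Notes 51 (1992), 117--123.

\bibitem{CFV} O. A. Chalykh, M. V. Feigin, A. P. Veselov, Multidimensional Baker--Akhiezer functions and Huygens' principle, Comm. Math. Phys. 206 (1999), 533--566.

\bibitem{Co1} T. Combot, Integrable homogeneous potentials of degree $-1$ in the plane with small eigenvalues, arXiv:1110.6130.

\bibitem{Co2} T. Combot, Rational integrability of trigonometric polynomial potentials on the flat torus, arXiv:1702.01432.

\bibitem{Dar} G. Darboux, Le\c cons sur la th\'eorie g\'en\'erale des surfaces, vol.\ 3, Gauthier-Villars, Paris, 1894.

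\bibitem{Glu} A. Glutsyuk, On polynomially integrable Birkhoff billiards on surfaces of constant curvature, J. Eur. Math. Soc. 23 (2021), 995--1049.

\bibitem{GIT} A. Glutsyuk, I. Izmestiev, S. Tabachnikov, Four equivalent properties of integrable billiards, Israel J. Math. 241 (2021), 693--719.

\bibitem{Hie} J. Hietarinta, Direct methods for the search of the second invariant, Phys. Rep. 147 (1987), 87--154.

\bibitem{Jac} C. G. J. Jacobi, Vorlesungen \"uber Dynamik, Reimer, Berlin, 1866.

\bibitem{KT1} V. V. Kozlov, D. V. Treshchev, On the integrability of Hamiltonian systems with toral position space, Math. USSR-Sb. 63 (1989), 121--139.

\bibitem{KT2} V. V. Kozlov, D. V. Treshchev, Billiards: a genetic introduction to the dynamics of systems with impacts, Amer. Math. Soc., Providence, 1991.

\bibitem{Lun} H. Lundmark, Higher-dimensional integrable Newton systems with quadratic integrals of motion, Stud. Appl. Math. 110 (2003), 257--296.

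\bibitem{MaP} A. J. Maciejewski, M. Przybylska, Darboux points and integrability of Hamiltonian systems with homogeneous polynomial potential, J. Math. Phys. 46 (2005), 062901.

\bibitem{Mag} W. Magnus, On the exponential solution of differential equations for a linear operator, Comm. Pure Appl. Math. 7 (1954), 649--673.

\bibitem{Mel} R. B. Melrose, Equivalence of glancing hypersurfaces, Invent. Math. 37 (1976), 165--191.

\bibitem{MRS} J. J. Morales-Ruiz, J.-P. Ramis, C. Sim\'o, Integrability of Hamiltonian systems and differential Galois groups of higher variational equations, Ann. Sci. \'Ecole Norm. Sup. 40 (2007), 845--884.

\bibitem{NaY} K. Nakagawa, H. Yoshida, A list of all integrable 2D homogeneous polynomial potentials with a polynomial integral of order at most 4 in the momenta, arXiv:nlin/0108051.

\bibitem{Prz} M. Przybylska, Darboux points and integrability of homogeneous Hamiltonian systems with three and more degrees of freedom, arXiv:0903.5063 and arXiv:0903.5069.

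\bibitem{Tan} K. Taniguchi, On the symmetry of commuting differential operators with singularities along hyperplanes, Int. Math. Res. Not. (2004), 1845--1867.

\bibitem{Woj} S. Wojciechowski, Integrable one-particle potentials related to the Neumann system and the Jacobi problem of geodesic motion on an ellipsoid, Phys. Lett. A 107 (1985), 106--111.

\bibitem{Zig} S. L. Ziglin, Branching of solutions and nonexistence of first integrals in Hamiltonian mechanics I, Funct. Anal. Appl. 16 (1982), 181--189.

\end{thebibliography}

\end{document}
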